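\documentclass[10pt,twoside,reqno]{amsart}
\usepackage[top=1.4in, bottom=1.4in, left=1in, right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\def\vp{\varphi}
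\def\ve{\varepsilon}
\def\px{\partial_x}

\title[Instability of SQG Fronts]{Nonlinear Instability of Planar SQG Fronts in Sobolev Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar front of the surface quasi-geostrophic (SQG) equation is nonlinearly unstable in $\dot H^s(\T)$ for every sufficiently large $s$: there are smooth periodic fronts whose $\dot H^s$-norm is arbitrarily small initially and arbitrarily large at a later time. The result holds both for the full contour dynamics equation and for its cubic approximation.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the zero solution of the initial value problem
\begin{align}\label{ivp}
\begin{split}
&\vp_t+\px\int_\R F'\left(\frac{\vp(x,t)-\vp(x+\eta,t)}{|\eta|}\right)\diff\eta=2\log|\px|\vp_x,\\
&\vp(x,0)=\vp_0(x)
\end{split}
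\end{align}
is unstable in Sobolev spaces of high order. Here $\vp(\cdot,t)$ is a real function of zero mean on $\T=\R/2\pi\Z$, and $F$ is the even function determined by $F(0)=0$ and either
\begin{equation}\label{defF}
F'(p)=p-\sinh^{-1}p\qquad\text{or}\qquad F'(p)=\tfrac16p^3 .
\end{equation}
The first choice gives the exact equation for a surface quasi-geostrophic (SQG) front $y=\vp(x,t)$. The second gives the approximate equation
\begin{equation}\label{cubic}
\vp_t+\frac12\px\Big\{\vp^2L\vp_{xx}-\vp L(\vp^2)_{xx}+\frac13L(\vp^3)_{xx}\Big\}=2L\vp_x,\qquad L=\log|\px|,
\end{equation}
of Hunter and Shu \cite{HS}. Hunter, Shu, and Zhang \cite{HSZ18} proved that \eqref{cubic} is locally well-posed in $\dot H^s(\T)$ for $s>7/2$, and that a solution of small slope persists as long as its $\dot H^s$-norm is bounded. It is natural to ask whether this norm remains small for all time if it is small initially. We prove that it need not.

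We write $\vp=\sum_{\xi\in\Z_*}\vp_\xi e^{i\xi x}$, with $\Z_*=\Z\setminus\{0\}$, and set
\[
\|\vp\|_{\dot H^s}^2=\sum_{\xi\in\Z_*}|\xi|^{2s}|\vp_\xi|^2,\qquad \omega(\xi)=\xi\log|\xi|,\qquad\omega(0)=0 .
\]
The notation $f\asymp g$ means that $f\lesssim g$ and $g\lesssim f$. The following two theorems hold for both functions in \eqref{defF}, with the same absolute constant $s_0$.

\begin{theorem}\label{thm1}
Let $s\ge s_0$. For all $\ve,M>0$, there exist a trigonometric polynomial $\vp_0$ and a time $T>0$ such that \eqref{ivp} has a smooth solution on $[0,T]$ with
\[
\|\vp_0\|_{\dot H^s}\le\ve,\qquad\|\vp(T)\|_{\dot H^s}\ge M,\qquad\sup_{0\le t\le T}\|\vp_x(t)\|_{L^\infty}\le\ve .
\]
\end{theorem}

This follows by scaling from a result that also bounds the time.

\begin{theorem}\label{thm2}
For every $M>1$ there is a constant $C_M$ with the following property. If $s\ge s_0$ and $0<\ve<\ve_0(s,M)$, then there exist a trigonometric polynomial $\vp_0$ and a time $T\le\ve^{-C_Ms}$ such that \eqref{ivp} has a smooth solution on $[0,T]$ with
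\[
\|\vp_0\|_{\dot H^s}\le\ve,\qquad\|\vp(T)\|_{\dot H^s}\ge M\ve,\qquad\sup_{0\le t\le T}\|\vp_x(t)\|_{L^\infty}\le\ve .
\]
\end{theorem}

We do not compute $s_0$. The theorems give arbitrarily large growth on finite time intervals; they do not produce a singularity, or a single solution whose norm is unbounded.

The main obstacle is that $\omega$ has no nontrivial four-wave resonances. The leading effect of the nonlinearity is therefore only to shift the frequencies of the Fourier modes. Resonances of higher order can move action to larger wavenumbers, but they are much weaker than this shift, which detunes them after a negligible fraction of the action has moved.

We overcome this obstacle by canceling the shift. The growth comes from a single near-resonance of high order between modes with wavenumbers of size $K\gg1$. We add to these a finite set of low modes, arranged in blocks of twelve that are exactly resonant because of the identity
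\begin{equation}\label{tensor}
\sum_{i=1}^3\sum_{j=1}^4\omega(\alpha_i\beta_j)=0\qquad\text{if}\quad\sum_i\alpha_i=\sum_j\beta_j=0 .
\end{equation}
Each block is an oscillator that follows the high modes adiabatically and, in doing so, changes their frequencies. One oscillator is placed near a fold bifurcation, where its response is large enough to cancel the leading part of the detuning. The others cancel the remainder to any prescribed order. No parameter is added to the equation; all of the tuning is done in the initial data.

The paper is organized as follows. Section~\ref{sec-sqg} describes SQG fronts and earlier work, and Section~\ref{sec-ham} gives a continuation criterion and the Hamiltonian form of \eqref{ivp}. We construct the resonances in Section~\ref{sec-res}, select the modes in Section~\ref{sec-modes}, and derive a normal form in Section~\ref{sec-nf}. The cancelation is proved in Proposition~\ref{prop-flat} of Section~\ref{sec-flat}, and the theorems are proved in Section~\ref{sec-inst}.

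\section{SQG fronts}\label{sec-sqg}

The SQG equation \cite{CMT},
\[
\theta_t+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\theta,
\]
has solutions in which $\theta$ takes one constant value above a graph $y=\vp(x,t)$ and another below it. After a normalization of the jump and a Galilean transformation, contour dynamics on the cylinder $\T\times\R$ reduces to \eqref{ivp} with the first choice of $F$ \cite{HS}. The planar front $\vp=0$ is linearly stable in every Sobolev space, and $\|\vp\|_{L^2}$ is conserved. Both versions of \eqref{ivp} are invariant under
\begin{equation}\label{scaling}
\vp(x,t)\mapsto\lambda^{-1}\vp\big(\lambda(x+2t\log\lambda),\lambda t\big),\qquad\lambda\in\N .
\end{equation}

Rodrigo \cite{Rod} proved local existence and uniqueness of smooth periodic fronts, and Gancedo \cite{Gan} constructed patches with Sobolev boundaries. On the real line, small localized fronts disperse and exist globally \cite{AA,HSZ21}; see \cite{CGI} for more singular generalized SQG fronts. Periodic fronts do not decay, and the long-time results that we know of for related compact problems are on the side of stability. They include lifespans of order $\ve^{-2}$ \cite{BCGS,MMS} and quasi-periodic solutions \cite{GIP,HHM} for nearly circular generalized SQG patches. We are not aware of an earlier proof that small periodic SQG fronts can become large.

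Theorem~\ref{thm1} has the same form as the theorem of Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} for the cubic Schr\"odinger equation on $\T^2$, which relies on an abundance of four-wave resonances; unbounded solutions of that equation are constructed in \cite{Chen}. For quasilinear equations on the circle, the closest results are those of Maspero and Murgante \cite{MM}, for a fractional Schr\"odinger equation, and of Langella, Maspero, Murgante, and Terracina \cite{LMMT}, for water waves with vorticity. Their mechanism is a resonant transport term that dominates a sublinear dispersion relation, whereas $\omega$ is superlinear. Growth for a quasilinear Schr\"odinger equation is also proved in \cite{CGIS}.

Several ingredients of our proof are classical. Drift along a line in action space on which a resonance is not detuned goes back to Nekhoroshev \cite{Nek}; see also \cite{BK}. The identity \eqref{tensor} is a form of the additivity of entropy. We also use a weak Birkhoff normal form as in \cite{BBM}, a tree recursion as in \cite{BG}, the Davenport--Heilbronn method \cite{DH}, and a theorem of Ax \cite{Ax}.

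\section{Hamiltonian form of the equation}\label{sec-ham}

In this section, we collect the properties of \eqref{ivp} that are needed later. The first lemma uses a version of the weighted energy in \cite{HSZ18}.

\begin{lemma}\label{lem-cont}
Smooth data with $\|\vp_{0x}\|_{L^\infty}\le1$ have a local smooth solution of \eqref{ivp}. It can be continued as long as $\|\vp_x\|_{L^\infty}\le1$ and $\|\vp\|_{\dot H^9}$ is bounded.
\end{lemma}

\begin{proof}
Write $\delta v=v(x)-v(x+\eta)$. If $g(x,\eta)$ and its derivatives of order at most four are $O((1+|\eta|)^{-2})$, then
\[
\int_\R g(x,\eta)\frac{1-e^{i\xi\eta}}{|\eta|}\diff\eta=2g(x,0)\log|\xi|+b(x)+O(|\xi|^{-1}),
\]
and this expansion may be differentiated twice in $x$. Indeed, after subtracting $g(x,0)$ times an even cutoff from $g$, the kernel is integrable and of bounded variation. Hence $\int g\,\delta v\,|\eta|^{-1}\diff\eta=2g(x,0)Lv+bv+\Rc v$, where $\Rc:H^{-1}\to L^2$ is bounded.

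Let $n\ge10$, $v=\px^n\vp$, and $g=F''(\delta\vp/\eta)$. The terms of $\px^{n+1}F'(\delta\vp/|\eta|)$ that contain $v$ or $v_x$ are $(g\,\delta v_x+(n+1)g_x\delta v)/|\eta|$. Every other term contains at least two difference quotients of derivatives of order less than $n$, and we estimate the highest in $L^2$ and the rest in $L^\infty$. With $\varrho=2-2F''(\vp_x)>0$, we get
\[
v_t=\varrho Lv_x+(n+1)\varrho_xLv-bv_x+\Rc_1,\qquad\|\Rc_1\|_{L^2}\lesssim\|v\|_{L^2},\quad\|b\|_{C^1}\lesssim1,
\]
where the constants depend on $\|\vp\|_{\dot H^{n-1}}$. For $f=\varrho^{2n+2}$, the operator $[L\px,f]-f_xL$ is bounded on $L^2$, so
\[
\frac{\diff}{\diff t}\int_\T\varrho^{2n+1}v^2\diff x=\int_\T v\big(f_xL-[L\px,f]\big)v\diff x+O(\|v\|_{L^2}^2)\lesssim\|v\|_{L^2}^2 .
\]
The same upper bound holds uniformly if a small viscosity is added to \eqref{ivp}. The case $n=10$ gives a uniform lifespan, induction on $n$ bounds all higher norms, and compactness gives a smooth solution. The same induction proves the continuation statement.
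\end{proof}

From now on we use $2t$ as the time variable. Let $z_\xi=|\xi|^{-1/2}\vp_\xi$, and define the actions $I_\xi=z_\xi z_{-\xi}$ for $\xi\in\N$. Then \eqref{ivp} is $\dot z_\xi=-i(\sgn\xi)\,\partial H/\partial z_{-\xi}$, where
\[
H=H_2+\sum_{m\ge4}\frac1{m!}\sum_{\xi_1+\dots+\xi_m=0}h_m(\xi_1,\dots,\xi_m)\vp_{\xi_1}\cdots\vp_{\xi_m},\qquad H_2=-\sum_{\xi\in\N}\omega(\xi)I_\xi,
\]
only even $m$ occur, and
\begin{equation}\label{hm}
h_m=\frac{F^{(m)}(0)}4\int_\R\prod_{j=1}^m(1-e^{i\xi_j\eta})\frac{\diff\eta}{|\eta|^{m-1}}
=\mathsf c_m\sum_{S\subset\{1,\dots,m\}}(-1)^{|S|}\xi_S^{m-2}\log|\xi_S| .
\end{equation}
Here $\xi_S=\sum_{j\in S}\xi_j$, the $\mathsf c_m$ are real constants, and $\mathsf c_4=1/4$. The second formula follows by expanding the product and taking finite parts. The first gives, directly and by H\"older's inequality,
\begin{equation}\label{hbound}
|h_m|\lesssim\frac{\prod_j|\xi_j|}{\min_j|\xi_j|^2},\qquad|h_4|\lesssim\prod_j|\xi_j|^{1/2}.
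\end{equation}
The Hamiltonian is analytic near zero in the complex space with norm $\|z\|=\sum\xi^2|z_\xi|$. In complex estimates, a variable and its conjugate are treated as independent.

We call $\xi_1,\dots,\xi_m$ the \emph{legs} of the monomial $z_{\xi_1}\cdots z_{\xi_m}$. Its \emph{charge} is the vector $b=(b_u)_{u\in\N}$, where $b_u$ is the number of legs equal to $u$ minus the number equal to $-u$. Its \emph{momentum} is $\sum b_uu$, and its \emph{divisor} is $b\cdot\omega=\sum b_u\omega(u)$. We write $|b|=\sum|b_u|$, denote unit vectors by $e_u$, and let $z^b$ be the monomial of least degree with charge $b$. All Hamiltonians below contain only monomials of zero momentum.

The quartic monomials of $H$ with zero charge add up to $\frac12I\cdot AI$, where
\[
A_{uy}=\tfrac12\big(1-\tfrac12\delta_{uy}\big)uy\,\Theta(u,y),\qquad
\Theta(u,y)=8\int_\R\sin^2\frac{u\eta}2\,\sin^2\frac{y\eta}2\,\frac{\diff\eta}{|\eta|^3}.
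\]
The kernel $\Theta$ is positive semidefinite, even in each variable, and homogeneous of degree two, with $\Theta(u,u)=4u^2\log2$. For $u,y>0$, formula \eqref{hm} gives $\Theta=\Theta_0+y^2(3+2\log u-2\log y)$, where
\[
\Theta_0(u,y)=(u+y)^2\log(u+y)+(u-y)^2\log|u-y|-2(u^2+y^2)\log u-3y^2 .
\]
Taylor expansion shows that
\begin{equation}\label{Theta-exp}
\Theta_0(u,y)=-\sum_{q\ge1}\frac{y^{2q+2}u^{-2q}}{q(q+1)(2q+1)}\qquad\text{for }y<u .
\end{equation}
If $b$ has zero momentum and $b_y=0$, then
\begin{equation}\label{Ab}
(Ab)_y=\tfrac12yf_b(y)+y^3\,b\cdot\omega,\qquad f_b(y)=\sum_ub_uu\,\Theta_0(u,y).
\end{equation}

\begin{lemma}\label{lem-quartic}
\begin{enumerate}[(a)]
\item A quartic monomial with zero momentum, nonzero charge, and legs of modulus at most $\Lambda$ has $|b\cdot\omega|\ge1/\Lambda$.
\item If $u_1,\dots,u_n>0$ are distinct, then a nontrivial linear combination of the functions $\Theta_0(u_j,y)$ and $y^4,y^6,\dots,y^{16}$ has at most $6n+16$ zeros in $y>0$.
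\item If $\sum b_u=0$, then $\int_0^\infty f_b(y)y^{-4}\diff y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If two legs are positive, the divisor is a second difference of $\omega$ with nonzero integer steps, and $\omega''\ge1/\Lambda$ on $(0,\Lambda]$. Otherwise, its modulus is $\omega(u_1+u_2+u_3)-\sum\omega(u_j)\ge\log3$ for some $u_j\in\N$.

(b) Since $\partial_y^3\Theta_0=2/(y+u)+2/(y-u)$, the third derivative of the combination is a nonzero rational function with at most $2n+13$ zeros. Apply Rolle's theorem on each of the $n+1$ intervals determined by the $u_j$.

(c) By homogeneity, the convergent integral $\int_0^\infty u\,\Theta_0(u,y)y^{-4}\diff y$ is independent of $u$.
\end{proof}

\section{Resonances}\label{sec-res}

In this section, we construct resonances and prove that their interaction coefficients are nonzero.

Let $\xi_1,\dots,\xi_m$ be real numbers with zero sum, where $m$ is even. For subsets $S\subset\{1,\dots,m-1\}$ of odd size, define $U_{\{j\}}=1$ and
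\begin{equation}\label{tree}
V_S=\sum h_{q+1}(-\xi_S,\xi_{S_1},\dots,\xi_{S_q})\prod_{i=1}^qU_{S_i},\qquad
U_S=\frac{\xi_SV_S}{D_S},\qquad D_S=\omega(\xi_S)-\sum_{j\in S}\omega(\xi_j),
\end{equation}
where the sum is over the partitions of $S$ into $q\ge3$ sets of odd size. The \emph{amplitude} $\Ac(\xi)=V_{\{1,\dots,m-1\}}$ is defined if $D_S\ne0$ for $3\le|S|\le m-3$, and it is homogeneous of degree $m-2$. It is a sum over trees with $m$ legs, with a factor $h$ at each vertex and a factor $\xi_S/D_S$ on each edge. By an edge we always mean an internal edge.

We use the following theorem of Ax \cite[Theorem 3]{Ax}: \emph{if $y_1,\dots,y_n$ are analytic functions on a connected manifold that are linearly independent over $\mathbb Q$ modulo constants, then the transcendence degree of $\C(y_1,\dots,y_n,e^{y_1},\dots,e^{y_n})$ over $\C$ is at least $n$ plus the generic rank of $\diff y_1,\dots,\diff y_n$.}

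In particular, on an open subset of $\R^d$, the logarithms of the moduli of pairwise nonproportional irreducible polynomials are algebraically independent over the field of rational functions.

For even $r\ge10$, let $\Vc$ be the analytic manifold, of dimension $r-2$, of points $\kappa\in(\R\setminus\{0\})^r$ such that $\sum\kappa_j=\sum\omega(\kappa_j)=0$ and the $|\kappa_j|$ are not all equal. We set
\[
\one=(1,\dots,1)\in\Z^r,\qquad\Ec=\Z\one+\{0,\pm e_1,\dots,\pm e_r\}.
\]

\begin{lemma}\label{lem-high}
Almost every $\kappa\in\Vc$ has the following properties.
\begin{enumerate}[(a)]
\item $\sum1/\kappa_j\ne0$, and $m\cdot\kappa\ne0$ for $m\in\Z^r\setminus\Z\one$. In particular, the $|\kappa_j|$ are distinct.
\item $\sum m_j\omega(\kappa_j)\ne\omega(m\cdot\kappa)$ for $m\in\Z^r\setminus\Ec$.
\item $\Ac(\kappa)\ne0$.
\item If $m\in\Z^r$, $t\in\R$, and $x,x'>0$ satisfy
\begin{equation}\label{moments}
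\sum_j(m_j-t)\kappa_j^{1-2q}+x^{1-2q}+(x')^{1-2q}=0\qquad\text{for }1\le q\le7,
\end{equation}
then $m-t\one=-(\sgn\kappa_i)e_i-(\sgn\kappa_j)e_j$ for some $i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on an arbitrary small connected open subset of $\Vc$.

{\bf 1.} The functions $\kappa_1,\dots,\kappa_{r-1}$ are algebraically independent. Otherwise, a polynomial relation of least degree has nonzero gradient on an open subset. This gradient is parallel to the normal vector $(y_j)_{j<r}$, where $y_j=\log|\kappa_j/\kappa_r|$, so $\C(\kappa,y)$ has transcendence degree at most $r-1$. But $r-3$ of the $y_j$ have independent differentials, and Ax's theorem gives the lower bound $2(r-3)>r-1$. This proves the claim, and (a) follows.

Now take $n$ pairwise nonproportional linear forms in $\kappa_1,\dots,\kappa_{r-1}$, among them $\kappa_1,\dots,\kappa_r$. By unique factorization, their logarithms are linearly independent over $\mathbb Q$ modulo constants. By Ax's theorem, their transcendence degree over $\C(\kappa)$ is at least $n+(r-2)-(r-1)=n-1$. The equation $\sum\omega(\kappa_j)=0$ eliminates $\log|\kappa_r|$, so the other $n-1$ logarithms are algebraically independent over $\C(\kappa)$.

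This proves (b) unless $m\cdot\kappa\equiv c\kappa_j$ for some $c$ and $j$. In that case, the two sides of (b) differ by $\kappa_j\omega(c)$, which vanishes only if $m\in\Ec$.

{\bf 2.} By Step 1, we may regard $\Ac$ as a rational function of independent variables $\log|\kappa_S|$, where $\emptyset\ne S\subsetneq\{1,\dots,r-1\}$. Let $S_i=\{1,\dots,2i+1\}$ for $1\le i\le(r-4)/2$, and use $D_{S_i}$ as a variable in place of $\log|\kappa_{S_i}|$. No other denominator depends on these variables. Multiply $\Ac$ by $\prod D_{S_i}$ and set every $D_{S_i}$ equal to zero. Only the tree that contains all of the edges $S_i$ survives, and its vertices are quartic. By \eqref{hm}, its $i$th vertex contains the variable $\log|\kappa_{2i}+\kappa_{2i+1}|$ with a nonzero coefficient. Hence $\Ac$ is not identically zero, which proves (c).

{\bf 3.} Fix $m$. Where the $|\kappa_j|$ are distinct and $m-t\one$ has at least six nonzero entries, the first six equations in \eqref{moments} have rank six with respect to $\kappa\in\R^r$, by Vandermonde's formula. They define a manifold of points $(\kappa,t,x,x')$ of dimension $r-3$, whose projection is a null set in $\Vc$. If $m-t\one$ has at most five nonzero entries, then at most seven distinct moduli occur in \eqref{moments}, so the total coefficient of each modulus vanishes. This gives (d).
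\end{proof}

Next, we approximate points of $\Vc$ by integers.

\begin{lemma}\label{lem-int}
For each $\nu\ge1$ there is a number $r_0(\nu)$ with the following property. Let $r\ge r_0(\nu)$ and $\kappa\in\Vc$, with $|\kappa_1|\ne|\kappa_2|$. For all sufficiently large $K$ and all $|\mu|\le1$, there exists $k\in\Z^r$ such that
\[
|k_j-K\kappa_j|\le\frac K{\log K},\qquad\sum k_j=0,\qquad\Big|\sum\omega(k_j)-\mu\Big|\le K^{-3\nu}.
\]
\end{lemma}

\begin{proof}
Let $V=K/\log K$. Choose an even function $0\le g\in C_c^\infty(-1,1)$ with $g(0)>0$, and let $\hat g(\alpha)=\int g(v)e^{-i\alpha v}\diff v$. We show that
\[
\sum_{k_1+\dots+k_r=0}g\Big(K^{3\nu}\big(\textstyle\sum\omega(k_j)-\mu\big)\Big)\displaystyle\prod_jg\Big(\frac{k_j-K\kappa_j}V\Big)
=\frac{K^{-3\nu}}{4\pi^2}\int_\R\int_{-\pi}^\pi\hat g(K^{-3\nu}\alpha)e^{-i\alpha\mu}\prod_j\Sigma_j\diff\beta\diff\alpha
\]
is positive, where
\[
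\Sigma_j(\alpha,\beta)=\sum_{k\in\Z}g\Big(\frac{k-K\kappa_j}V\Big)e^{i\alpha K\omega(k/K)+i\beta k}.
\]

{\bf 1.} The region $|\alpha|>K^{3\nu+1}$ is negligible. If $K^{-1/2}\le|\alpha|\le K^{3\nu+1}$, choose $2\le n\le3\nu+4$ so that $\lambda=|\alpha|K^{1-n}$ lies in $[K^{-3/2},K^{-1/2}]$. The $n$th derivative of the phase has size $\lambda$. Van der Corput's estimate \cite[Theorem 5.13]{Tit} and summation by parts give
\[
|\Sigma_j|\lesssim K\lambda^{1/(2^n-2)}+K^{1-2^{2-n}}\lambda^{-1/(2^n-2)}\lesssim K^{1-c_\nu},
\]
where $c_\nu>0$ depends only on $\nu$. This region contributes $O(K^{r-rc_\nu})$.

{\bf 2.} If $|\alpha|<K^{-1/2}$, the derivative of the phase has modulus at most $\pi+o(1)$. By Poisson summation, we may replace each sum by an integral, with an error smaller than any power of $K$. Put $k=K\kappa_j+Vv$ and $(\alpha',\beta')=V(\alpha,\beta)$. The constant phases cancel because $\kappa\in\Vc$, and the product becomes
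\[
V^r\prod_j\int g(v)e^{i\alpha'\phi_j(v)+i\beta'v}\diff v,\qquad\phi_j(v)\to(1+\log|\kappa_j|)v\quad\text{in }C^\infty[-1,1].
\]
At least one of the first two phases has derivative $\gtrsim|\alpha'|+|\beta'|$ in modulus, so the product of the integrals is $O((1+|\alpha'|+|\beta'|)^{-3})$. By dominated convergence, the contribution of this region is asymptotic to a positive multiple of
\[
K^{-3\nu}V^{r-2}\iint_{\R^2}\prod_j\hat g\big(\alpha'(1+\log|\kappa_j|)+\beta'\big)\diff\alpha'\diff\beta' .
\]
The last integral is $4\pi^2$ times the density at zero of the image of $\prod g(v_j)\diff v$ under a linear map onto $\R^2$, so it is positive. The lemma follows if $rc_\nu>3\nu+3$.
\end{proof}

The low modes are provided by the next result.

\begin{proposition}\label{prop-low}
Let $P\ge1$ and $N\ge12$. There are disjoint finite sets $B_0,\dots,B_P,\Yc\subset\N$, with $|B_i|=12$ and $|\Yc|\ge20N$, and charges $b_i$ supported in $B_i$, such that the following statements hold with $\Lc=\sum\Z b_i$.
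\begin{enumerate}[(a)]
\item Each $b_i$ has six entries $1$ and six entries $-1$, zero momentum, and zero divisor. The legs of $z^{b_i}$ have nonzero amplitude.
\item If a charge $l$ is supported in the union of these sets, $|l|\le N$, and $l\cdot\omega=\omega(\sum l_uu)$, then $l\in\Lc$ or $l\in\Lc\pm e_u$ for some $u$ in the union.
\item $b_0\cdot Ab_0<0$, $\sum_u(b_0)_uu^5\ne0$, and $(-1)^ib_0\cdot Ab_i>0$ for $1\le i\le P$.
\item Every vector in $\R^{P+1}$ is a nonnegative combination of the vectors $(f_{b_i}(y))_{0\le i\le P}$ with $y\in\Yc$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first allow real wavenumbers. The legs of each block are the products $\alpha_i\beta_j$ in \eqref{tensor}, where $\alpha$ has signs $(+,+,-)$ and $\beta$ has signs $(+,+,-,-)$. The parameters of the different blocks and the elements of $\Yc$ are independent variables.

{\bf 1. Open conditions.} As $\alpha\to(1,0,-1)$ and $\beta\to(1,0,0,-1)$, four legs tend to $1,1,-1,-1$ and the others tend to zero. Summing over the legs, we get
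\[
b_0\cdot Ab_0=\frac12\sum_{u,v}uv\,\Theta(u,v)-\log2\sum_uu^4\to-4\log2 .
\]
We may therefore fix parameters for which all moduli of legs are distinct and $b_0\cdot Ab_0<0$. By Lemma~\ref{lem-quartic}(b)--(c), every nontrivial combination of the $f_{b_i}$ is negative somewhere outside the blocks. By compactness of the unit sphere, one finite set $\Yc$ contains such a point for every combination, which is equivalent to (d). We enlarge $\Yc$ so that $|\Yc|\ge20N$. These properties persist on an open set of parameters.

We show that each remaining condition, apart from the signs of $b_0\cdot Ab_i$, fails only on a nowhere dense set. We use the independence of logarithms, and the fact that a bilinear form of rank at least two is irreducible.

{\bf 2. Relations.} Suppose that the equation in (b) holds identically on an open set. Every irreducible factor of $\sum l_uu$, if this polynomial is nonzero, must be one of the forms $\alpha_i$, $\beta_j$, or $y\in\Yc$. Hence $\sum l_uu\equiv cu'$ for a constant $c$ and one of the modes $u'$. The terms without logarithms give $\omega(c)=0$, so $c\in\{0,\pm1\}$, and $l'=l-ce_{u'}$ satisfies $l'\cdot\omega\equiv0$.

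It follows that $l'$ vanishes on $\Yc$. If $l'_{ij}$ is its multiplicity on the signed leg $\alpha_i\beta_j$ of a block, then the coefficients of $\log|\alpha_i|$ and $\log|\beta_j|$ give $\sum_jl'_{ij}\beta_j\equiv0$ and $\sum_il'_{ij}\alpha_i\equiv0$. Thus $l'_{ij}$ is constant, and $l'\in\Lc$. This proves (b) generically, and shows that the amplitudes are defined.

{\bf 3. Amplitudes.} Divide the legs of a block into the four triples
\[
S_j=\{(1,j),(2,j+1),(3,j+2)\},\qquad j\in\Z/4\Z .
\]
Their momenta $\xi_{S_j}$ are bilinear forms of rank two. Suppose that a set $S$ of legs, with indicator matrix $E$, has $\xi_S\equiv c\,\xi_{S_1}$ for some $c\ne0$. Testing on differences of unit vectors gives
\[
E_{ii}-E_{ij}-E_{ji}+E_{jj}=2c\quad(1\le i<j\le3),\qquad E_{11}-E_{14}-E_{21}+E_{24}=c .
\]
Thus $c=\pm1$, and $S$ or its complement is either $S_1$ or the union of $S_1$ with the fourth column. The same holds for each $S_j$. Among these sets, only $S_j$ and its complement have odd size, so $\log|\xi_{S_j}|$ occurs in no denominator except $\pm D_{S_j}$.

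As in Lemma~\ref{lem-high}, multiply $\Ac$ by $\prod D_{S_j}$ and set these four variables equal to zero. The surviving tree has a quartic vertex for each $S_j$, joined to a central quartic vertex. Each outer vertex contains the logarithm of $\alpha_1\beta_j+\alpha_2\beta_{j+1}$, and the central vertex contains that of
\[
\xi_{S_1\cup S_2}=(\alpha_1-\alpha_3)(\beta_1+\beta_2)+\alpha_2(\beta_2+\beta_3).
\]
These forms have rank two and, by the preceding classification, are not proportional to any $\xi_{S_j}$. By \eqref{hm}, the coefficients of their logarithms are nonzero sums of squares. All five vertices are therefore nonzero, so $\Ac\not\equiv0$.

{\bf 4. Conclusion.} The polynomial $\sum(b_0)_uu^5=(\sum\alpha_i^5)(\sum\beta_j^5)$ is nonzero. If $u$ and $v$ are legs of the blocks $0$ and $i$, then the logarithm of the irreducible polynomial $u+v$ occurs exactly once in $b_0\cdot Ab_i$, so $b_0\cdot Ab_i\not\equiv0$.

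We choose rational parameters outside the finitely many nowhere dense sets and multiply all wavenumbers by a common denominator. Every condition is invariant under this scaling. Finally, we replace $b_i$ by $-b_i$ where necessary to get the signs in (c).
\end{proof}

\section{Choice of the modes}\label{sec-modes}

In this section, we fix the parameters of the construction and estimate the divisors. The asymptotic parameter is $K\to\infty$, and
\begin{equation}\label{scales}
a=K^{-\nu},\qquad\sigma_*=K^{-2s-2}
\end{equation}
will be the amplitude of the low modes and the action of the high modes.

Implied constants may depend on everything except $K$. Exponents are treated more carefully. We write $C$ for absolute exponents and $C'$ for exponents that depend only on $\nu$. The number $\nu$ is an absolute constant that is large compared with all of the exponents $C$, and $s_0$ is large compared with all of the exponents $C'$. Thus, $aK^C$ and $\sigma_*^{1/2}K^{C'}$ are small.

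Let $M>1$ and $s\ge s_0$. For a large odd integer $q$, let $r=3q+1$, and consider the vector with $q$ entries $-1$, then $2q$ entries $\beta$, and last entry $R=q(1-2\beta)$. It belongs to $\Vc$ if
\[
R\log R=2q\beta\log(1/\beta).
\]
By the intermediate value theorem, this equation has a solution $\beta\in(1/4,1/2)$, and then $R\ge q\log2/\log q$. Taking $q$ large and perturbing this vector, we obtain $r\ge r_0(\nu)$ and $\kappa\in\Vc$, depending only on $M$, that satisfy Lemma~\ref{lem-high} and
\begin{equation}\label{kappa}
|\kappa_j|<2\ \ (j<r),\qquad\kappa_r^3\ge48rM^2,\qquad\kappa_r^2\ge100r .
\end{equation}

We set
\[
P=100r\lceil s+1\rceil,\qquad N=100P,
\]
and apply Proposition~\ref{prop-low}. The elements of $B_0\cup\dots\cup B_P\cup\Yc$ are the \emph{low modes}. In each block we choose a mode $u_i$ with $(b_i)_{u_i}=1$, and for $i\ge1$ we choose a second mode $u_i'\in B_i$.

We consider vectors $J$, supported on the low modes, that vanish at the $u_i$ and $u_i'$ and equal $1$ at the other modes of the blocks. By \eqref{Ab} and Proposition~\ref{prop-low}(d), there is such a vector $J^\infty$ with $J^\infty_y\ge2$ for $y\in\Yc$ and $b_i\cdot AJ^\infty=0$ for all $i$.

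Let $\lambda_y=-\frac1{12}y^5\sum1/\kappa_j$. We choose $k$ by Lemma~\ref{lem-int}, with $\mu=a^2K^{-1}\lambda\cdot J^\infty$, and let $n$ be the charge of $z_{k_1}\cdots z_{k_r}$. By \eqref{Theta-exp} and \eqref{Ab},
\begin{equation}\label{An}
n\cdot\omega=a^2K^{-1}\lambda\cdot J^\infty+O(a^3),\qquad K(An)_y\to\lambda_y\quad\text{for each low mode }y .
\end{equation}

The $|k_j|$ are the \emph{high modes}. A leg is \emph{active} if its modulus is a low or a high mode, and \emph{passive} otherwise. We write $z=(z^a,w)$ for the active and passive variables. The \emph{high charge} $m\in\Z^r$ of a monomial has $m_j$ equal to the number of legs $k_j$ minus the number of legs $-k_j$, so $z^n$ has high charge $\one$. The \emph{low charge} $l$ is the restriction of the charge to the low modes.

\begin{lemma}\label{lem-div1}
Consider a monomial of zero momentum and degree at most $N$ with at most one passive leg. Either its charge $b$ lies in $\Lc+\Z n$, or $|b\cdot\omega|\gtrsim1$. If its high charge is not in $\Ec$, then $|b\cdot\omega|\gtrsim K$.
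\end{lemma}

\begin{proof}
Since the momentum vanishes,
\[
b\cdot\omega=K\sum b_u\omega(u/K)=K\Big(\sum m_j\omega(\kappa_j)-\omega(m\cdot\kappa)+o(1)\Big),
\]
and the last statement follows from Lemma~\ref{lem-high}(b). If $m\in\Z\one\pm e_j$, there is a passive leg $\mp k_j+q$ with $q\ne0$ bounded, and $b\cdot\omega=q\log K+O(1)$. If $m\in\Z\one$, then
\[
b\cdot\omega=l\cdot\omega-\omega\Big(\sum l_uu\Big)+O(a^2),
\]
and $-\sum l_uu$ is either zero or the passive leg. The latter fact excludes $l\in\Lc\pm e_u$, so the result follows from Proposition~\ref{prop-low}(b).
\end{proof}

Let $\Pi_K$ be the affine space of vectors $J$, with the prescribed values on the blocks, such that
\begin{equation}\label{PiK}
b_i\cdot AJ=0\quad(0\le i\le P),\qquad a^2n\cdot AJ=n\cdot\omega .
\end{equation}
The restrictions of $Ab_0,\dots,Ab_P,\lambda$ to $\Yc$ are linearly independent by Lemma~\ref{lem-quartic}(b). It follows from \eqref{An} that the distance from $J^\infty$ to $\Pi_K$ tends to zero.

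A \emph{pair charge} is a charge of zero momentum whose passive part is $\pm(e_\xi+e_{\xi'})$ and whose active part has norm at most $N$. There are $O(K)$ pair charges, and they all have $\xi,\xi'=O(K)$.

\begin{lemma}\label{lem-div2}
For large $K$, there exists $J^K\in\Pi_K$ with $|J^K-J^\infty|\le1$ such that
\[
|b\cdot(\omega-a^2AJ^K)|\ge a^2K^{-16}\qquad\text{for every pair charge }b .
\]
\end{lemma}

\begin{proof}
Since $b\cdot AJ=O(K\log K)$, we need only consider charges with $|b\cdot\omega|\le a$. We claim that the gradient of $J\mapsto b\cdot AJ$ along $\Pi_K$ then has length at least $K^{-14}$. Given this claim, we have to avoid $O(K)$ slabs of width $2K^{-2}$, and the lemma follows.

Suppose that the claim fails along a sequence $K\to\infty$. We may assume that $l$ and $m$ are fixed, that the passive part of $b$ is $e_\xi+e_{\xi'}$ with $\xi\ge\xi'$, and that $\xi/K\to x$ and $\xi'/K\to x'$.

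{\bf 1.} Suppose that $x'=0$. Then $x=-m\cdot\kappa$ and $\sum m_j\omega(\kappa_j)+\omega(x)=0$, so $m\in\Ec$. If $m\notin\Z\one$, then $\xi=|k_j|+q$ and $\xi'=-q+O(1)$, where $0\ne q=o(K)$. This gives
\[
b\cdot\omega=q\big(\log(K/|q|)+O(1)\big),
\]
which is impossible. Hence $m\in\Z\one$, and $\xi+\xi'$ is bounded. We may therefore assume that either $\xi,\xi'$ are both constant or $x,x'$ are both positive. Write $b=b'+b''$, where $b'$ is fixed and $b''$ is supported on wavenumbers of size $K$.

{\bf 2.} By linear algebra, there are real numbers $t_i,t$, depending on $K$, such that
\[
A\Big(b-\sum t_ib_i-tn\Big)=O(K^{-14})\qquad\text{on }\Yc .
\]
At least $19N$ points of $\Yc$ lie outside the support of $b$. At these points, \eqref{Theta-exp} and \eqref{Ab} give
\[
f_{b'-\sum t_ib_i}(y)-\sum_{q=1}^7\frac{K^{1-2q}\mathfrak m_q}{q(q+1)(2q+1)}y^{2q+2}=O\big((1+|t|)K^{-14}\big),
\]
where
\[
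\mathfrak m_q=\sum_u(b''-tn)_u(u/K)^{1-2q}.
\]
The first term involves at most $2N$ fixed functions $\Theta_0(u,\cdot)$. By Lemma~\ref{lem-quartic}(b), every coefficient on the left-hand side is $O((1+|t|)K^{-14})$. Since $\sum1/\kappa_j\ne0$, the coefficient with $q=1$ shows that $t$ is bounded. It follows that $\mathfrak m_q\to0$ for $q\le7$, and that $b'$ lies in the real span of the $b_i$.

In particular, $b'$ has no passive part, so $x,x'>0$, and \eqref{moments} holds for a limit point of $t$. By Lemma~\ref{lem-high}(d), $b-b'$ differs by a fixed integer multiple of $n$ from the charge of $z_\xi z_{\xi'}z_{-|k_i|}z_{-|k_j|}$. Since $b'$ has zero momentum and zero divisor, Lemma~\ref{lem-quartic}(a) gives $|b\cdot\omega|\gtrsim1/K$, a contradiction.
\end{proof}

\section{Normal form}\label{sec-nf}

In this section, we separate the active modes from the passive ones. Both transformations below change only finitely many variables, so they do not lose derivatives. We set $\Lambda=K^{30}$.

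\begin{proposition}\label{prop-nf1}
There is a real analytic symplectic map $\Phi=\mathrm{Id}+O(K^C\|z\|^3)$ on a ball $\|z\|\le cK^{-90}$, which commutes with translations and involves only the modes $|\xi|\le\Lambda$, with the following properties.
\begin{enumerate}[(a)]
\item $H\circ\Phi=H_2+\frac12I\cdot AI+\Rc_4+O(K^C\|z\|^6)$, where $\Rc_4$ is quartic, and each of its monomials has either at least three passive legs, or two passive legs one of which exceeds $\Lambda$ in modulus.
\item The terms of $H\circ\Phi$ of degree at most $N$ with at most one passive leg form a polynomial $H^0(z^a)$ whose charges lie in $\Lc+\Z n$. Its coefficients of degree $m$ are $O(K^{Cm})$. The terms of $H\circ\Phi$ of degree greater than $N$ add up to $O((K^C\|z\|)^{N+1})$.
\item The coefficient of $z^{b_i}$ in $H^0$ is a nonzero real constant $c_i$, and the coefficient $c_*$ of $z^n$ satisfies $|c_*|\asymp K^{3r/2-2}$.
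\item A monomial of degree $r+\ell$ that is divisible by $z^n$ has coefficient $O(K^{C\ell}|c_*|)$ in $H^0$.
\end{enumerate}
Moreover, $\Phi(z^a,0)$ is supported in $|\xi|\lesssim K$.
\end{proposition}

\begin{proof}
{\bf 1. Construction.} For the degrees $4,6,\dots,N$ in turn, we remove the monomials with at most one passive leg whose charges are not in $\Lc+\Z n$. To do so, we compose with the time-one flow of a polynomial $\chi$ such that $\{H_2,\chi\}$ is minus the sum of these monomials. Their legs are $O(K)$, and their divisors are $\gtrsim1$ by Lemma~\ref{lem-div1}.

We then remove the quartic monomials of nonzero charge with exactly two passive legs and no leg larger than $\Lambda$, using Lemma~\ref{lem-quartic}(a). This last generator is quadratic in $w$. Its flow fixes the points with $w=0$ and does not create terms of degree at most $N$ with at most one passive leg.

The supremum of a homogeneous polynomial on the unit ball is comparable to the supremum of its coefficients divided by $\prod\xi_j^2$. Selecting monomials is therefore a bounded operation. By conservation of momentum, passing from $\chi$ to its vector field costs a factor $O(\Lambda^4)$.

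Let $\rho=\Lambda^{-3}$. If the Hamiltonian is $H_2+O(\rho^4)$ on a ball of radius comparable to $\rho$, then the vector field of $\chi$ is $O(\Lambda^5\rho^3)=o(\rho)$, and $\{H_2,\chi\}=O(\rho^4)$. The new Hamiltonian is then $H_2+O(\rho^4)$ on the ball of half the radius. Parts (a) and (b) follow by induction and Cauchy's estimates.

{\bf 2. Trees.} We next estimate the coefficients in (d), using the variables $|\xi|\vp_\xi$. In the Lie series, we replace each $\{H_2,\chi\}$ by minus the removed monomials. A coefficient of $H^0$ is then a sum of boundedly many terms indexed by trees.

A tree with $v$ vertices carries $v$ coefficients of $H-H_2$, a factor $O(|\xi|^3)=O(K^3)$ from the bracket on each of its $v-1$ edges, and $v-1$ reciprocal divisors. The divisors belong to distinct connected subtrees, any two of which are nested or disjoint. Each of these subtrees, viewed as a monomial, has at most one passive leg.

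By \eqref{hbound}, a vertex is always $O(1)$, and it is $O(K^{-2})$ if all of its legs have size $K$. A divisor is always $\gtrsim1$. If every vertex is $O(K^{-2})$ and every divisor is $\gtrsim K$, then the term is
\[
O\big(K^{-2v}K^{3(v-1)}K^{-(v-1)}\big)=O(K^{-2}).
\]
We show that at most $C\ell$ vertices and divisors fail to satisfy these better bounds. This is clear if $\ell\ge r/10$, so assume that $\ell<r/10$. The $\ell$ extra legs then have total high charge zero.

Call an edge \emph{exceptional} if the high charge of the legs on one side of it, and hence on either side, lies in $\Ec$. By Lemma~\ref{lem-high}(a), the wavenumber of any other edge is at distance $\gtrsim K$ from $0$ and from all $\pm k_j$.

Suppose that one side of an exceptional edge contains the legs $k_j$, $j\in S$, of $z^n$, together with $\ell'$ extra legs. Since $\ell<r/10$, its high charge differs from $0$ or from $\one$ by at most a unit vector. After exchanging the sides, we may assume the former, so $|S|\le\ell'+1$. A side has at least three legs, so $\ell'\ge1$, and this side has at most $3\ell'$ legs. Two such sides cannot cover all the legs, so they are nested or disjoint. The maximal ones contain at most $3\ell$ legs altogether, and therefore there are at most $3\ell$ exceptional edges.

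A vertex that is not $O(K^{-2})$ meets an extra leg or an exceptional edge, so there are at most $7\ell$ such vertices. If the divisor of a subtree is not $\gtrsim K$, then its high charge lies in $\Ec$ by Lemma~\ref{lem-div1}. All edges leaving it, including a possible passive one, are then exceptional. Such a subtree is a union of some of the at most $3\ell+1$ components obtained by cutting the exceptional edges. There are at most $6\ell$ such subtrees other than the whole tree, and the whole tree is not divided.

Thus the coefficient is $O(K^{C\ell-2})$, which is $O(K^{C\ell+3r/2-2})$ in the variables $z$. This proves (d), given (c).

{\bf 3. Leading coefficients.} Let $\xi_1,\dots,\xi_m$ be the legs of $z^{b_i}$ or $z^n$, and let $c$ be the coefficient of $\prod\vp_{\xi_j}$ in $H^0$. The map $\Phi$ takes the vector field of $H\circ\Phi$ to that of $H$. In this identity of power series, set all variables except $\vp_{\xi_1},\dots,\vp_{\xi_{m-1}}$ equal to zero. By (b), the vector field of $H\circ\Phi$ is then linear up to degree $m-1$, except for the term coming from $c$.

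Let $U_S$ be the coefficient of $\prod_{j\in S}\vp_{\xi_j}$ in the $\xi_S$-component of $\Phi$, with $U_S=0$ if $\xi_S=0$. Comparing coefficients gives the recursion \eqref{tree} for $|S|\le m-3$. For $S=\{1,\dots,m-1\}$, it gives
\[
c=\Ac(\xi)-D_SU_S/\xi_S .
\]
For a block, $D_S=0$. For $z^n$, we have $D_S=-n\cdot\omega=O(a^2)$. Moreover, $U_S=O(K^{r-2})$ by the count in Step 2, applied to the Lie series of a coordinate function, with no exceptional edges. Hence $c=K^{r-2}(\Ac(\kappa)+o(1))$, and (c) follows from Lemma~\ref{lem-high}(c) and Proposition~\ref{prop-low}(a).
\end{proof}

We now remove the terms that create or destroy two passive waves. Let $J$ be a vector of low actions such that
\begin{equation}\label{Jclass}
J=a^2\big(J^K+O(K^{-31})\big),\qquad J_{u_i}=0,\qquad J_{u_i'}\asymp a^2K^{-31}.
\end{equation}
For the low modes other than $u_0,\dots,u_P$, write $z_u=(J_u+Y_u)^{1/2}e^{-i\theta_u}$, and denote all of the remaining variables by $z'$. For $1\le\tau\le2$, let
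\[
\Dc_\tau=\big\{|Y_u|<a^3K^{2\tau},\quad|\operatorname{Im}\theta_u|<\tau\log K,\quad\|z'\|<a^{3/2}K^\tau\big\}.
\]
On these domains, $\|z\|\lesssim aK^2$. We denote the sum of the passive actions by $\Nc$. Its flow rotates $w$ and preserves $\Dc_\tau$.

\begin{proposition}\label{prop-nf2}
There is a real analytic symplectic embedding $\Psi:\Dc_1\to\Dc_2$, which involves only modes $|\xi|\lesssim K$ and satisfies $\Psi=\mathrm{Id}+O(K^{C'}\|w\|)$, such that
\begin{equation}\label{final-nf}
H\circ\Phi\circ\Psi=H^0(z^a)+H^1(z^a,w)+O(K^{C'}\|w\|^3)+O(K^{-P})\qquad\text{on }\Dc_1 .
\end{equation}
All of the terms are analytic, $H^1=O(K^{C'}\|w\|^2)$, and $\{\Nc,H^1\}=0$.
\end{proposition}

\begin{proof}
Let $\Omega=-\omega+AJ$ and $H_\Omega=\Omega\cdot(I-J)$. By Lemma~\ref{lem-div2} and \eqref{Jclass}, we have $|b\cdot\Omega|\ge\frac12a^2K^{-16}$ for every pair charge. By Proposition~\ref{prop-nf1}(a) and \eqref{hbound}, we can write $H\circ\Phi=\text{const}+H_\Omega+f$ on $\Dc_2$, where
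\begin{equation}\label{fbound}
|f|\lesssim a^{11/2}K^C+\Lambda^{-1}a^5K^8\lesssim a^5K^{-22}.
\end{equation}
Let $f^\sharp$ be the part of $f$ that is quadratic in $w$ and has two passive legs of the same sign. The map $f\mapsto f^\sharp$ is bounded in the supremum norm on each $\Dc_\tau$.

Let $\delta=1/(3P)$, and suppose that \eqref{fbound} holds and $|f^\sharp|\le\epsilon$ on $\Dc_\tau$, where $\epsilon\lesssim a^5K^{-22}$. Expand $f^\sharp$ in a Fourier series in $\theta$ and a Taylor series in the active components of $z'$. Let $f_1$ consist of the terms whose combined order is at most $N$. On $\Dc_{\tau-\delta}$, we have
\[
|f^\sharp-f_1|\lesssim K^{-\delta N}\epsilon\le K^{-2}\epsilon .
\]
The function $f_1$ has $O(K)$ terms, with coefficients depending on $Y$, and each term has a pair charge. Hence $\{H_\Omega,\chi\}=-f_1$ has a solution with $|\chi|\lesssim a^{-2}K^{17}\epsilon$.

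The function $\chi$ depends on $O(K)$ modes of size $O(K)$. By Cauchy's estimates, its vector field on $\Dc_{\tau-\delta}$, measured relative to the radii of that domain, is
\[
O\big(K^5a^{-3}K^{-2}\sup|\chi|\big)=O(a^{-5}K^{20}\epsilon)=O(K^{-2}).
\]
Its flow $\Psi^t$ therefore maps $\Dc_{\tau-3\delta}$ into $\Dc_{\tau-2\delta}$ for $0\le t\le1$, and $\Psi^1$ replaces $f$ by
\[
f-f_1+\int_0^1\{f-(1-t)f_1,\chi\}\circ\Psi^t\diff t=f-f_1+O(K^{-2}\epsilon).
\]
Thus \eqref{fbound} is preserved and $\epsilon$ is replaced by $O(K^{-2}\epsilon)$. After $P$ steps, $f^\sharp=O(K^{-P})$ on $\Dc_1$.

Every generator is quadratic in $w$. Consequently, $\Psi$ fixes the points with $w=0$, and its derivative there preserves the splitting $(z^a,w)$. By Proposition~\ref{prop-nf1}(b), the terms of order at most one in $w$ remain equal to $H^0+O(K^{-P})$. The quadratic terms with passive legs of opposite signs form $H^1$. The remaining bounds follow from Cauchy's estimates.
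\end{proof}

\section{Cancelation of the frequency shift}\label{sec-flat}

In this section, we study the finite-dimensional Hamiltonian $H^0$. Let $X_i=I_{u_i}$ and $\sigma=I_{k_r}$. Since the charges of $H^0$ lie in $\Lc+\Z n$, its flow conserves
\begin{equation}\label{integrals}
I-\sum_{i=0}^PX_ib_i-\sigma n .
\end{equation}
We denote the low part of this vector by $J$, and we fix its components at $|k_1|,\dots,|k_{r-1}|$ to be $\sigma_*$. The reduced variables
\[
\zeta_i=-\frac{c_i}{|c_i|}\,\frac{z^{b_i}}{\prod_{u\in B_i\setminus\{u_i\}}|z_u|},\qquad
\zeta_*=\frac{c_*}{|c_*|}\,\frac{z^n}{\prod_{j<r}|z_{k_j}|}
\]
satisfy $|\zeta_i|^2=X_i$, $|\zeta_*|^2=\sigma$, and $\dot\zeta=-i\,\partial H^0/\partial\bar\zeta$. We write $H^0=G+G_*$, where $G$ consists of the monomials of zero high charge. Then $G$ depends on $\zeta_*$ only through $\sigma$, and $\partial_\sigma G$ is the detuning of the high resonance.

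\begin{proposition}\label{prop-flat}
There is a vector $J$ satisfying \eqref{Jclass} with the following property. In the coordinates $\bx\in\R^{2P+2}$ for $(\zeta_0,\dots,\zeta_P)$ defined in \eqref{coords} below, the Hamiltonian vector field $W(\bx,\sigma)$ of $G$ has a bounded family of zeros $\bx_*(\sigma)$, $0\le\sigma\le\sigma_*$, such that:
\begin{enumerate}[(a)]
\item $\partial_\sigma G(\bx_*(\sigma),\sigma)=O(K^{-P})$;
\item the matrix $\mathsf A(\sigma)=\partial_\bx W(\bx_*(\sigma),\sigma)$ has simple, nonzero, purely imaginary eigenvalues, and its inverse, its spectral projections, and their $\sigma$-derivatives are $O(K^{C'})$;
\item the derivatives of order at most two of $\bx_*$, $W$, and $\partial_\sigma G$ are $O(K^{C'})$ for bounded $\bx$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf 1. Expansion of $G$.} Let
\[
Q_{ij}=b_i\cdot Ab_j,\qquad Q_{*i}=n\cdot Ab_i,\qquad Q_{**}=n\cdot An .
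\]
By \eqref{An} and Proposition~\ref{prop-low}(c), we have $Q_{*i}=O(K^{-1})$ and $|Q_{*0}|\asymp K^{-1}$. The triangle inequality for the semidefinite kernel $\Theta$, together with \eqref{kappa}, gives
\[
\lim_{K\to\infty}K^{-4}Q_{**}\ge\log2\,\big[2(\kappa_r^2-4r)^2-\kappa_r^4-16r\big]>0 .
\]
Hence
\[
\varkappa=Q_{*0}^2/Q_{**}\asymp K^{-6}.
\]
Let $g_i=|c_i|\prod_{u\in B_i\setminus\{u_i\}}J_u^{1/2}$. We keep $J_u=a^2$ at the modes of the blocks other than the $u_i$ and $u_i'$, so $g_0=|c_0|a^{11}$. Since $Q_{00}<0$, we can define $X_*\asymp a^{22/3}$ by
\begin{equation}\label{fold}
Q_{00}+\tfrac12g_0X_*^{-3/2}=\varkappa .
\end{equation}

Let $D_i$ and $D_*$ be the derivatives with respect to $X_i$ and $\sigma$, at $X=0$ and $\sigma=0$, of the part of $H^0$ with zero charge. Then
\begin{equation}\label{detunings}
D_i=b_i\cdot AJ+O(a^4K^C),\qquad D_*=-n\cdot\omega+n\cdot AJ+O(a^4K^C),
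\end{equation}
and the $J$-derivatives of the errors are $O(a^2K^C)$. For complex $\zeta_i,\bar\zeta_i=O(X_*^{1/2})$ and $\sigma=O(X_*)$, Proposition~\ref{prop-nf1} gives
\begin{align}\label{Gexp}
\begin{split}
G={}&\text{const}+D_*\sigma+\sum_iD_iX_i+\frac12Q_{**}\sigma^2+\sigma\sum_iQ_{*i}X_i+\frac12\sum_{i,j}Q_{ij}X_iX_j\\
&-2\sum_ig_i\re\zeta_i+O(aX_*^2).
\end{split}
\end{align}
Indeed, the Hessian of the part with zero charge is $A+O(a^2K^C)$. Each $z^{b_i}$ is $O(X_*^2)$, any further pair of legs contributes a factor $O(a^2K^C)$, and replacing $I_u$ by $J_u$ in $z^{b_i}$ causes a relative error $O(X_*a^{-2}K^{31})$.

{\bf 2. Choice of $J$.} Let
\[
\epsilon=K^{-1},\qquad\Delta=K^{-8}X_*,\qquad\Delta_0=(2\varkappa g_0X_*^{1/2})^{1/2}\asymp K^{-3}X_* .
\]
Fix numbers $0<x_1<\dots<x_P$ such that the $d_i=Q_{0i}/x_i$ have distinct moduli. Let $\gamma_0\in\R$ and $\gamma_1,\dots,\gamma_P>0$ be parameters in a fixed compact set. We require that
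\begin{align*}
&g_i=\gamma_i\Delta(\epsilon\varkappa\Delta)^{1/2},\qquad D_i=\Delta d_i-Q_{0i}X_*\qquad(1\le i\le P),\\
&D_0=g_0X_*^{-1/2}-Q_{00}X_*,\qquad D_*=Q_{*0}(\epsilon\gamma_0\Delta-X_*).
\end{align*}
The first condition determines $J_{u_i'}\asymp a^2K^{-31}$.

The other conditions are $P+2$ equations for $(J_y)_{y\in\Yc}$, whose right-hand sides are $O(X_*)$. The leading terms in \eqref{detunings} vanish at $J=a^2J^K$, by \eqref{PiK}. After the last equation is multiplied by $K$, their linear part has a bounded right inverse. A contraction argument therefore gives a solution that satisfies \eqref{Jclass} and depends continuously on $\gamma$.

{\bf 3. Rescaling.} We define $\bx=(p,q,v_1,\dots,v_P)\in\R^2\times\C^P$ and $\tilde\sigma$ by
\begin{equation}\label{coords}
\zeta_0=(X_*+\Delta p)^{1/2}e^{-i\varkappa\Delta q/\Delta_0},\qquad
\zeta_i=(\epsilon\varkappa\Delta)^{1/2}v_i,\qquad\sigma=\frac{\varkappa\Delta}{Q_{*0}}\tilde\sigma .
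\end{equation}
By \eqref{fold}, the function $D_0X+\frac12Q_{00}X^2-2g_0X^{1/2}$ has a critical point at $X_*$ with second derivative $\varkappa$, and its third derivative is $O(1/X_*)$. The definition of $\varkappa$ makes the quadratic terms in $p$ and $\tilde\sigma$ a perfect square. Dropping a constant, we find from \eqref{Gexp} that $G=\varkappa\Delta^2\tilde G$, where
\begin{equation}\label{Gtilde}
\tilde G=\frac12(p+\tilde\sigma)^2+\frac12q^2+\epsilon\gamma_0\tilde\sigma+\epsilon\sum_{i=1}^P\Big[(d_i+Q_{0i}p)|v_i|^2-2\gamma_i\re v_i\Big]+O(\epsilon^2)
\end{equation}
on any fixed complex polydisc.

To verify the error, note that the cubic terms in $p$ contribute $O(\Delta/(\varkappa X_*))=O(\epsilon^2)$, and the higher terms involving $q$ contribute $O(\Delta/X_*)$. The terms $\sigma X_i$ and $X_iX_j$ with $i,j\ge1$ contribute $O(\epsilon\varkappa)$, and the error in \eqref{Gexp} contributes $O(aK^{22})$. The vector field $W$ is
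\begin{equation}\label{W}
\dot p=-\Delta_0\partial_q\tilde G,\qquad\dot q=\Delta_0\partial_p\tilde G,\qquad\dot v_i=-i\Delta\epsilon^{-1}\partial_{\bar v_i}\tilde G .
\end{equation}

{\bf 4. Cancelation.} The equations for a critical point of $\tilde G$ in $\bx$ are an $O(\epsilon)$-perturbation of
\[
p=-\tilde\sigma,\qquad q=0,\qquad(d_i+Q_{0i}p)v_i=\gamma_i .
\]
By the implicit function theorem, they have a solution $\bx_*$ that is analytic in a fixed disc $|\tilde\sigma|\le c$, real for real $\tilde\sigma$, and continuous in $\gamma$. The critical value is $\epsilon E(\tilde\sigma)$, where
\[
E(\tilde\sigma)=\gamma_0\tilde\sigma-\sum_{i=1}^P\frac{\mu_i}{1-x_i\tilde\sigma}+O(\epsilon),\qquad\mu_i=\frac{\gamma_i^2}{d_i}.
\]
Up to errors $O(\epsilon)$, its Taylor coefficients of orders $1,\dots,P$ are
\begin{equation}\label{jets}
\gamma_0-\sum_i\mu_ix_i,\qquad-\sum_i\mu_ix_i^j\quad(2\le j\le P).
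\end{equation}
By Lagrange interpolation, these numbers vanish when
\[
\mu_i=\frac{(-1)^P}{x_i^2\prod_{j\ne i}(x_i-x_j)},\qquad\gamma_0=\sum_i\mu_ix_i .
\]
This value of $\mu_i$ has sign $(-1)^i$, as does $d_i$ by Proposition~\ref{prop-low}(c). It therefore corresponds to some $\gamma_i>0$.

With $\gamma_P$ fixed, \eqref{jets} is a local diffeomorphism of $(\gamma_0,\dots,\gamma_{P-1})$, by Vandermonde's formula. By Brouwer's theorem, for large $K$ there are nearby parameters for which the first $P$ Taylor coefficients of $E-E(0)$ vanish exactly. Then $E'(\tilde\sigma)=O(|\tilde\sigma|^P)$. Since $|\tilde\sigma|\le K^{C'}\sigma_*\le\epsilon$ for $0\le\sigma\le\sigma_*$, this proves (a). Part (c) follows from Cauchy's estimates.

{\bf 5. Eigenvalues.} In the variables $(p,q)$ and $(v,\bar v)$, equations \eqref{Gtilde}--\eqref{W} give
\[
\mathsf A=\begin{pmatrix}\Delta_0&0\\0&\Delta\end{pmatrix}
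\left[\begin{pmatrix}\mathsf J&0\\O(1)&\operatorname{diag}(\mp id_j)\end{pmatrix}+O(\epsilon)\right],\qquad
\mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Consider circles of radius $c\Delta_0$ about $\pm i\Delta_0$ and of radius $c\Delta$ about $\pm i\Delta d_j$, where $c$ is small. Since $\Delta\ll\Delta_0$, the triangular structure shows that the resolvent is $O(1/\Delta)$ on these circles. This remains true as the $O(\epsilon)$ term is deformed to zero, so each circle encloses exactly one eigenvalue.

The spectrum of a real Hamiltonian matrix is symmetric about the imaginary axis, so these eigenvalues are imaginary. The bounds in (b) follow from the resolvent estimate and (c).
\end{proof}

\section{Instability}\label{sec-inst}

In this section, we follow the solution until the mode $k_r$ has absorbed a fixed fraction of the action $\sigma_*$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
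Define $K$ by $\ve^2=2^{2s+2}r/K$, and choose $J$ by Proposition~\ref{prop-flat}. Let
\[
Z=\sigma_*^{-1/2}\zeta_*,\qquad\Gamma=|c_*|\sigma_*^{r/2-1},
\]
so that $K^{-P/100}\le K^{-r(s+1)}\lesssim\Gamma\ll1$. By Proposition~\ref{prop-nf1}(d),
\begin{equation}\label{Gstar}
G_*=\sigma_*\Gamma\big[(Z+\bar Z)g(|Z|^2)+O(a)\big],\qquad g(X)=\prod_{j<r}(1+X\sgn\kappa_j)^{1/2},
\end{equation}
for bounded complex $\bx$ and complex $|Z|,|\bar Z|\le3/4$. The equation
\begin{equation}\label{limit}
\frac{\diff Z}{\diff\tau}=-i\,\partial_{\bar Z}\big[(Z+\bar Z)g(|Z|^2)\big],\qquad Z(0)=0
\end{equation}
has the solution $Z=-i\varrho$, where $\varrho'=g(\varrho^2)$. It reaches $|Z|=1/2$ at a time $\tau_*$ that is independent of $K$. We set $T_*=\tau_*/\Gamma$.

In the coordinates of \eqref{final-nf}, take initial data with $w=0$, $Z=0$, $\bx=\bx_*(0)$, and the chosen values of the integrals \eqref{integrals}. The corresponding function $\vp_0$ is a trigonometric polynomial.

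{\bf 1. The initial norm.} Split $z^a=z^{\rm lo}+z^{\rm hi}$ into its low and high modes. By conservation of momentum, the $\xi$-component of $\Phi(z^{\rm lo},0)$ vanishes to order at least $|\xi|/u_{\max}$ in $z^{\rm lo}$, where $u_{\max}$ is the largest low mode. This component is therefore $O((aK^C)^{\max(1,|\xi|/u_{\max})})$, and these components contribute $O(aK^C)=o(\ve)$ to the $\dot H^s$-norm. Moreover,
\begin{equation}\label{highpart}
\big\|\Phi(z^a,0)-\Phi(z^{\rm lo},0)-z^{\rm hi}\big\|\lesssim a^2K^C\sigma_*^{1/2}=o(\sigma_*^{1/2}),
\end{equation}
and this difference is supported in $|\xi|\lesssim K$. By \eqref{scales} and \eqref{kappa},
\[
\|\vp_0\|_{\dot H^s}^2=2\sigma_*\sum_{j<r}|k_j|^{2s+1}+o(K^{-1})\le\ve^2 .
\]

{\bf 2. The passive modes.} Let $\bu=\bx-\bx_*(\sigma)$. Consider the largest subinterval of $[0,T_*]$, starting at zero, on which the solution is smooth, the integrals \eqref{integrals} have changed by at most $K^{-P/10}$, and
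\begin{equation}\label{boot}
\|\vp\|_{\dot H^s}\le1,\qquad\Nc\le K^{-P/2},\qquad|\bu|\le\sigma_*^{1/2}\Gamma,\qquad|Z|\le2/3 .
\end{equation}
We improve all of these bounds except the first.

The transformations do not change the modes $|\xi|>\Lambda$, so $\sum|\xi|^{2s}|w_\xi|^2\lesssim\Lambda^{2s}$. For $s\ge18$, interpolation gives
\[
\|w\|\lesssim\Big(\sum\xi^6|w_\xi|^2\Big)^{1/2}\lesssim\Lambda^3\Nc^{5/12}\lesssim K^{90-5P/24}\le K^{-P/5}.
\]
In particular, the solution stays well inside $\Dc_1$, and $\|\vp_x\|_{L^\infty}\lesssim aK^2=o(\ve)$. Since $\Nc$ commutes with $H^0$ and $H^1$, equation \eqref{final-nf} and Cauchy's estimates give
\[
|\dot\Nc|\lesssim K^{-P}+K^{C'}\|w\|^3\lesssim K^{C'-5P/8}.
\]
As $T_*\lesssim K^{P/100}$, it follows that $\Nc=o(K^{-P/2})$.

The active variables satisfy the equations of $H^0$ with errors $O(K^{C'-P/5})$, so the integrals \eqref{integrals} change by $o(K^{-P/10})$. Passing to $(\bx,Z)$ and freezing the integrals at their initial values costs at most a factor $K^{C'}\sigma_*^{-2}$. Thus $(\bx,Z)$ satisfies the reduced equations of $G+G_*$ with errors $O(K^{-P/20})=o(\sigma_*\Gamma^2)$.

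{\bf 3. The high resonance.} By Proposition~\ref{prop-flat} and \eqref{boot},
\[
|\partial_\sigma G(\bx,\sigma)|\lesssim K^{-P}+K^{C'}\sigma_*^{1/2}\Gamma=o(\Gamma).
\]
The equation for $Z$ is
\[
\dot Z=-iZ\,\partial_\sigma G-i\sigma_*^{-1}\partial_{\bar Z}G_*+o(\sigma_*\Gamma^2).
\]
In the time $\tau=\Gamma t$, it is an $o(1)$-perturbation of \eqref{limit}. By Gr\"onwall's inequality,
\begin{equation}\label{Zsol}
Z(t)=-i\varrho(\Gamma t)+o(1),\qquad|\dot Z|\lesssim\Gamma,\qquad|\dot\sigma|\lesssim\sigma_*\Gamma .
\end{equation}
This improves the bound on $Z$.

{\bf 4. The low modes.} The Hamiltonian $G$ does not contribute to $\dot\sigma$. Using \eqref{Gstar} and Taylor expansion about $\bx_*(\sigma)$, we get
\[
\dot\bu=\mathsf A(\sigma)\bu+B(Z)+O\big(K^{C'}(|\bu|^2+\sigma_*\Gamma|\bu|+\sigma_*\Gamma^2)\big).
\]
Here $B(Z)$ is the sum of the $\bx$-component of the vector field of $G_*$ and its contribution to $-\bx_*'(\sigma)\dot\sigma$, both evaluated at $\bx=\bx_*(\sigma)$. The function $B$ and its gradient are $O(K^{C'}\sigma_*\Gamma)$. By \eqref{boot} and \eqref{Zsol}, the vector $\tilde\bu=\bu+\mathsf A^{-1}B$ satisfies
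\[
\frac{\diff\tilde\bu}{\diff t}=\mathsf A(\sigma)\tilde\bu+O(K^{C'}\sigma_*\Gamma^2),\qquad\tilde\bu(0)=O(K^{C'}\sigma_*\Gamma).
\]
Let $\pi_j(\sigma)$ be the spectral projections of $\mathsf A(\sigma)$, and let $\mathsf E=\sum_j|\pi_j\tilde\bu|\ge|\tilde\bu|$. Since the eigenvalues are imaginary, Proposition~\ref{prop-flat}(b) gives
\[
\dot{\mathsf E}\lesssim K^{C'}\sigma_*\Gamma(\mathsf E+\Gamma).
\]
Hence $|\bu|\lesssim K^{C'}\sigma_*\Gamma=o(\sigma_*^{1/2}\Gamma)$ for $t\le T_*$, which improves the bound on $\bu$.

{\bf 5. The final norm.} By Lemma~\ref{lem-cont} and Steps 2--4, either $\|\vp\|_{\dot H^s}$ reaches $1\ge M\ve$ at some time $T\le T_*$, or \eqref{boot} holds on all of $[0,T_*]$. In the second case, we take $T=T_*$. Then $\sigma(T)=(\frac14+o(1))\sigma_*$ by \eqref{Zsol}. The estimates in Step 1, including \eqref{highpart}, and the bound on $w$ show that the action of the mode $k_r$ in the original variables is also $(\frac14+o(1))\sigma_*$. Therefore, by \eqref{kappa},
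\[
\|\vp(T)\|_{\dot H^s}^2\ge\frac{\kappa_r^{2s+1}}{3K}=\frac{(\kappa_r/2)^{2s+1}}{6r}\ve^2\ge\frac{\kappa_r^3}{48r}\ve^2\ge M^2\ve^2 .
\]
In both cases, $T\lesssim K^{r(s+1)}$, so $T\le\ve^{-3rs}$ for small $\ve$. Since $r$ depends only on $M$, the theorem holds with $C_M=3r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We may assume that $M>\ve$. For a large integer $\lambda$, apply Theorem~\ref{thm2} with growth factor $M/\ve$ and initial size $\lambda^{1-s}\ve$. The transformation \eqref{scaling} multiplies the $\dot H^s$-norm by $\lambda^{s-1}$ and preserves the maximum slope, so the rescaled solution has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} A.~Ai and O.-N.~Avadanei, Well-posedness for the surface quasi-geostrophic front equation, \emph{Nonlinearity} 37 (2024).

\bibitem{Ax} J.~Ax, On Schanuel's conjectures, \emph{Ann. of Math.} 93 (1971), 252--268.

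\bibitem{BBM} P.~Baldi, M.~Berti, and R.~Montalto, KAM for autonomous quasi-linear perturbations of KdV, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016).

\bibitem{BG} F.~A.~Berends and W.~T.~Giele, Recursive calculations for processes with $n$ gluons, \emph{Nuclear Phys. B} 306 (1988).

\bibitem{BCGS} M.~Berti, S.~Cuccagna, F.~Gancedo, and S.~Scrobogna, Paralinearization and extended lifespan for solutions of the $\alpha$-SQG sharp front equation, arXiv:2310.15963.

\bibitem{BK} A.~Bounemoura and V.~Kaloshin, Generic fast diffusion for a class of non-convex Hamiltonians with two degrees of freedom, \emph{Mosc. Math. J.} 14 (2014).

\bibitem{CGIS} Y.~Cacchi\`o, F.~Giuliani, F.~Iandoli, and R.~Scandone, Long time strong Sobolev instability for quasilinear NLS, arXiv:2609.37593.

\bibitem{Chen} X.~Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.

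\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010), 39--113.

\bibitem{CMT} P.~Constantin, A.~J.~Majda, and E.~Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7 (1994), 1495--1533.

\bibitem{CGI} D.~C\'ordoba, J.~G\'omez-Serrano, and A.~D.~Ionescu, Global solutions for the generalized SQG patch equation, \emph{Arch. Ration. Mech. Anal.} 233 (2019).

\bibitem{DH} H.~Davenport and H.~Heilbronn, On indefinite quadratic forms in five variables, \emph{J. London Math. Soc.} 21 (1946), 185--193.

\bibitem{Gan} F.~Gancedo, Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces, \emph{Adv. Math.} 217 (2008).

\bibitem{GIP} J.~G\'omez-Serrano, A.~D.~Ionescu, and J.~Park, Quasiperiodic solutions of the generalized SQG equation, arXiv:2303.03992.

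\bibitem{HHM} Z.~Hassainia, T.~Hmidi, and N.~Masmoudi, KAM theory for active scalar equations, arXiv:2110.08615.

\bibitem{HS} J.~K.~Hunter and J.~Shu, Regularized and approximate equations for sharp fronts in the surface quasi-geostrophic equation and its generalizations, \emph{Nonlinearity} 31 (2018); arXiv:1709.03194.

\bibitem{HSZ18} J.~K.~Hunter, J.~Shu, and Q.~Zhang, Local well-posedness of an approximate equation for SQG fronts, \emph{J. Math. Fluid Mech.} 20 (2018); arXiv:1801.02718.

\bibitem{HSZ21} J.~K.~Hunter, J.~Shu, and Q.~Zhang, Global solutions of a surface quasi-geostrophic front equation, \emph{Pure Appl. Anal.} 3 (2021); arXiv:1808.07631.

\bibitem{LMMT} B.~Langella, A.~Maspero, F.~Murgante, and S.~Terracina, Transfer of energy for pure-gravity water waves with constant vorticity, arXiv:2604.08343.

\bibitem{MM} A.~Maspero and F.~Murgante, One dimensional energy cascades in a fractional quasilinear NLS, arXiv:2408.01097.

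\bibitem{MMS} R.~Montalto, F.~Murgante, and S.~Scrobogna, Quadratic lifespan for the sublinear $\alpha$-SQG sharp front problem, arXiv:2402.06364.

\bibitem{Nek} N.~N.~Nekhoroshev, An exponential estimate of the time of stability of nearly-integrable Hamiltonian systems, \emph{Russian Math. Surveys} 32 (1977), no.~6, 1--65.

\bibitem{Rod} J.~L.~Rodrigo, On the evolution of sharp fronts for the quasi-geostrophic equation, \emph{Comm. Pure Appl. Math.} 58 (2005), 821--866.

\bibitem{Tit} E.~C.~Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\end{thebibliography}

\end{document}
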